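\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\cA}{{\mathcal A}}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Dimension-free analyticity of the density of states]{Dimension-free analyticity\\ of the density of states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We add an iid potential with a positive density, analytic in a strip, to an arbitrary Hermitian matrix whose rows are uniformly $2/3$-summable. We prove that the averaged resolvent continues analytically through the whole real axis, in operator norm, with bounds that depend neither on the size of the matrix nor on its geometry. In particular, the density of states is real analytic at every energy and every disorder on every graph of bounded degree, amenable or not. For Gaussian potentials the averaged propagator decays exponentially in time. A bound on the norm of the matrix alone does not suffice.
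\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

Craig and Simon \cite{CS1,CS2} proved in 1983 that the integrated density of states (IDS) of an ergodic Schr\"odinger operator on $\Z^d$ is log-H\"older continuous. In that generality nothing better is true \cite{GaK}. The strength of their theorem is that it asks so little of the model, and it has been carried far beyond the lattice: to non-linear circle cocycles by Gorodetski and Kleptsyn \cite{GK}, and to large classes of infinite graphs by Bordenave \cite{Bo}. For iid potentials with a bounded density there is an equally robust statement. By Wegner's estimate \cite{W} the IDS is Lipschitz, whatever the underlying graph.

Much more regularity is expected when the single-site density is smooth. In dimension one the IDS is $C^\infty$ under mild assumptions \cite{ST,CK}. On $\Z^d$, smoothness or analyticity has been established at large disorder or large energy \cite{ET,CFS,BCKP,KKN}, at weak disorder outside the free spectrum \cite{F}, and in the localized regime \cite{DKM}; see \cite{DFS} for correlated potentials. On the Bethe lattice there are results at large disorder \cite{DK,Ka}. The results closest to ours concern the Cauchy distribution, for which the average can be computed exactly \cite{Ll,KK}. Acosta and Klein \cite{AK} proved analyticity on the Bethe lattice for distributions close to the Cauchy one, and Fischer and Hasler \cite{FH} obtained bounds uniform in the disorder for distributions with a Cauchy convolution factor.

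Here we show that analyticity requires no assumption on the disorder or the energy, no closeness to the Cauchy distribution, and no geometry. Theorem \ref{t.main} below uses only a bound on the rows of the hopping matrix. It covers all graphs of bounded degree, magnetic fields, bounded deterministic backgrounds and power-law hopping, with the same constants. For instance, it applies to the Gaussian model on the Bethe lattice at weak disorder, where there is absolutely continuous spectrum \cite{Kl}.

The proof rests on two observations. The first is that, as far as the averaged resolvent can tell, any admissible density \emph{almost} has a Cauchy factor of small width $\gamma$. The error is a complex measure whose mass can be made smaller than any given power of $\gamma$. By Lloyd's argument \cite{Ll}, the Cauchy factor turns into absorption at every site. The errors, however, occur with a positive density and have no sign. A cluster expansion is of no use on a graph of exponential growth, since the decay rate $\gamma$ is much smaller than the growth rate. The second observation, Lemma \ref{l.product}, replaces the expansion. It says that the inverse of a strictly dissipative matrix can be integrated against a product of complex measures with no loss in the volume.

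Section \ref{s.2} contains the setting, the main result and its proof. In Section \ref{s.3} we derive the consequences for the density of states and for the averaged dynamics, and show that the condition on the rows cannot be replaced by a bound on the norm.

\section{Preliminaries and Main Result}\label{s.2}

\subsection{Preliminaries}
For $K\ge1$ let $\cA(K)$ be the class of Hermitian matrices $A=(A_{xy})_{x,y\in X}$, indexed by any finite or countable set $X$, such that
\begin{equation}\label{e.rows}
\sup_{x\in X}\ \sum_{y\in X}|A_{xy}|^{2/3}\le K .
\end{equation}
Conditions of this type are familiar from the fractional moment method \cite{AM}. From \eqref{e.rows} we get $\sum_y|A_{xy}|\le K^{3/2}$, and hence $\|A\|\le K^{3/2}$. The condition holds for every Hermitian matrix with bounded entries supported on the diagonal and the edges of a graph of bounded degree. It also holds on $\Z^d$ when $|A_{xy}|\le C(1+|x-y|)^{-a}$ with $a>3d/2$.

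We call a probability density $\rho$ \emph{admissible} if it is strictly positive on $\R$ and, for some $h\in(0,\frac12]$, extends holomorphically to the strip $|\im v|<4h$ with
\[
\sup_{|t|<4h}\int_\R|\rho(u+it)|\,du<\infty .
\]
Gaussian densities are admissible, and so is the convolution of a Gaussian with any probability measure. The class is invariant under translations and dilations, so the strength of the disorder is arbitrary.

Let $V=\diag(V_x)$, where the $V_x$ are iid with density $\rho$. We study
\[
H=A+V,\qquad \overline G(z)=\E\,(H-z)^{-1}\quad(\im z>0).
\]
For an operator $Q$ we write $\im Q=(Q-Q^*)/2i$. Recall that a bounded operator with $\im Q\ge\delta>0$ is invertible, and $\|Q^{-1}\|\le1/\delta$. The total variation of a complex measure $\m$ is denoted by $\|\m\|$.

\subsection{Main result}

\begin{theorem}\label{t.main}
Let $\rho$ be an admissible density, $K\ge 1$, and $J\subset\R$ a compact interval. There are $\delta,C>0$, depending only on $\rho$, $K$ and $J$, with the following property. For every $A\in\cA(K)$ the function $\overline G$ continues from the upper half-plane to a norm-holomorphic function on $\{z:\dist(z,J)<\delta\}$, and on this set
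\[
\|\overline G(z)\|_{\ell^2(X)\to\ell^2(X)}\le C .
\]
\end{theorem}

\begin{remark}\label{r.random}
Since the constants are uniform, $A$ may also be random, provided that it is independent of $V$ and almost surely belongs to $\cA(K)$.
\end{remark}

\begin{remark}
Some condition beyond boundedness of $A$ is needed, see Proposition \ref{p.cusp}. We do not claim that the exponent $2/3$ is optimal. The proof uses both the positivity and the analyticity of $\rho$, and it says nothing about Bernoulli potentials.
\end{remark}

\subsection{Proof of the main result}

We need three lemmas. The first one deals with products of complex measures. The total variation of such a product may grow exponentially with the number of factors, but the following bound does not.

\begin{lemma}\label{l.product}
Let $X$ be finite. For $x\in X$ let $\m_x$ be a complex measure on a space $\Xi_x$ with $\m_x(\Xi_x)=1$ and $\|\m_x\|\le1+\varepsilon$, where $\varepsilon\le1$. Let $Q(\xi)$ and $U(\xi)$ be $X\times X$ matrices that depend measurably on $\xi\in\prod_x\Xi_x$. Assume that
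\begin{enumerate}
\item each entry of $Q$ and of $U$ depends on at most $n$ coordinates of $\xi$;
\item $|Q_{xy}(\xi)|\le b_{xy}$, where the matrix $b$ has row and column sums at most $B$;
\item $\im Q(\xi)\ge\delta$, and $U(\xi)$ is diagonal with $\|U(\xi)\|\le1$.
\end{enumerate}
Put $\m=\bigotimes_x\m_x$ and $\theta=(1+\sqrt{3\varepsilon})^{2n}-1$. If $\theta B<\delta$, then
\[
\Big\|\int Q^{-1}U\,d\m\Big\|\le\frac{1+\theta}{\delta-\theta B}.
\]
\end{lemma}

\begin{proof}
As in the augmented space formalism \cite{Mo}, we regard the integral as a matrix element of one operator on a larger space. We then move the complex weights into this operator by a similarity, in the spirit of \cite{CT}.

Let $\pi_x=|\m_x|/\|\m_x\|$ and $g_x=d\m_x/d\pi_x$. Then $|g_x|=\|\m_x\|$ and $\int g_x\,d\pi_x=1$, so
\[
\|g_x-1\|^2_{L^2(\pi_x)}=\|\m_x\|^2-1\le3\varepsilon .
\]
Define an operator on $L^2(\pi_x)$ by
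\[
N_x\varphi=\Big(\int\varphi\,(g_x-1)\,d\pi_x\Big)\one .
\]
It satisfies $\|N_x\|\le\sqrt{3\varepsilon}$, $N_x\one=0$ and $N_x^2=0$. Hence $S_x=1+N_x$ has inverse $1-N_x$, it fixes $\one$, and $\langle\one,S_x\varphi\rangle=\int\varphi\,d\m_x$.

Let $\pi=\bigotimes\pi_x$ and $S=\bigotimes S_x$. For a bounded function $\varphi(\xi)$, viewed as a multiplication operator on $L^2(\pi)$, we get
\begin{equation}\label{e.vac}
\int\varphi\,d\m=\langle\one,S\varphi S^{-1}\one\rangle .
\end{equation}
If $\varphi$ depends on at most $n$ coordinates, all other factors of $S$ commute with it and cancel. Therefore
\begin{equation}\label{e.local}
\|S\varphi S^{-1}-\varphi\|\le\theta\,\|\varphi\|_\infty .
\end{equation}

Now let $Q$, $U$ and $S$ act on $\ell^2(X)\otimes L^2(\pi)$, and put $\tilde Q=SQS^{-1}$, $\tilde U=SUS^{-1}$. By \eqref{e.local} and the Schur test, $\|\tilde Q-Q\|\le\theta B$ and $\|\tilde U\|\le1+\theta$. Thus $\im\tilde Q\ge\delta-\theta B$. By \eqref{e.vac}, for $\phi,\psi\in\ell^2(X)$,
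\[
\int\langle\phi,Q^{-1}U\psi\rangle\,d\m=\langle\phi\otimes\one,\ \tilde Q^{-1}\tilde U\,(\psi\otimes\one)\rangle ,
\]
and the lemma follows.
\end{proof}

The second lemma extracts the Cauchy factor. Exact deconvolution by a Cauchy density of width $\gamma$ may produce negative tails of mass comparable to $\gamma$, which is far too much. But the functions that we integrate will be holomorphic at infinity. They see the tails only through the moments of $1/v$, and these moments can be reproduced on a bounded interval, where $\rho$ is positive.

\begin{lemma}\label{l.cauchy}
Let $\rho$ be admissible and $r,M\ge1$. There are $C>0$ and arbitrarily small $\gamma>0$ for which one can find functions $\nu,f$, holomorphic in $|\im v|<2h$ and real on $\R$, and a complex measure $\kappa$ on
\[
Z=\{\im v\ge h\}\cup\{|v|\ge r\},
\]
with the following properties.
\begin{enumerate}
\item[(a)] $\int(|\nu|+|f|)(u+it)\,du\le C$ for $|t|<2h$.
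\item[(b)] $\int_\R\max(-\nu,0)\,du\le\gamma^M$ and $\|\kappa\|\le\gamma^M$.
\item[(c)] For every rational function $F$ that is bounded on $\{\im v\ge-\gamma\}$,
\[
\int_\R\rho(u)F(u-i\gamma)\,du=\int_\R(\nu+f)(u)F(u)\,du .
\]
\item[(d)] For every rational function $F$ that is bounded on $Z$,
\[
\int_{\R+ih}f(v)F(v)\,dv=\int F\,d\kappa .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use a number $s\ge2r$ and a large even integer $j$, both chosen at the end. The constants $C_1,C_2\ge 1$ are absolute. The constants $C$ may depend on $\rho$ and $s$, but not on $j$ or $\gamma$.

\emph{Deconvolution.} For $\gamma\le h/2$ define $\beta$ by $\hat\beta(\xi)=(e^{\gamma|\xi|}-1)\hat\rho(\xi)$. The Fourier transform of $\beta(\cdot+it)$ is
\[
\frac{(e^{\gamma|\xi|}-1)e^{-t\xi}}{\cosh 3h\xi}\cdot\big(\hat\rho(\xi)\cosh3h\xi\big).
\]
The second factor is the Fourier transform of the integrable function $\re\rho(\cdot+3ih)$. For $|t|\le2h$ the first factor has norm at most $C\gamma$ both in $L^1(\R)$ and in the Sobolev space $H^1(\R)$. Hence $\beta$ is holomorphic in $|\im v|<2h$, real on $\R$, and
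\begin{equation}\label{e.beta}
\|\beta(\cdot+it)\|_{L^1}+\|\beta(\cdot+it)\|_{L^\infty}\le C\gamma,\qquad |t|<2h .
\end{equation}
The convolution of $\rho+\beta$ with the Poisson kernel of height $\gamma$ equals $\rho$. By the Poisson formula, (c) holds as soon as $\nu+f=\rho+\beta$.

\emph{Cutoffs.} Let $g(v)=(j/\pi)^{1/2}e^{-jv^2}$. For any Borel set $I\subset\R$,
\begin{equation}\label{e.cut}
|(\one_I*g)(v)|\le e^{j}e^{-j\dist(\re v,I)^2},\qquad|\im v|\le1 .
\end{equation}
Put $\chi=\one_{[-2s,2s]}*g$ and $\chi_1=\one_{[2s,3s]}*g$. On $\R$ both take values in $[0,1]$, and $\chi_1\ge1/4$ on $[2s,3s]$.

\emph{Matching the moments.} On real polynomials of degree at most $j$ consider the scalar product and the linear functional
\[
(p,q)=\int_{|u|\ge s}p\,q\,\chi_1\,\Big(\frac su\Big)^jdu,\qquad
\Lambda(q)=\int_{|u|\ge s}q\,(1-\chi)\beta\,\Big(\frac su\Big)^jdu .
\]
Since $j$ is even, $(q,q)\ge\frac14 3^{-j}\int_{2s}^{3s}q^2$. Expanding $q$ in the Legendre polynomials of $[2s,3s]$ we obtain
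\[
|q(v)|\le C_1^{\,j}(1+|v|/s)^j(q,q)^{1/2},\qquad v\in\C .
\]
With \eqref{e.beta} this gives $|\Lambda(q)|\le C\gamma(2C_1)^j(q,q)^{1/2}$. So the polynomial $p$ defined by $(p,\cdot)=\Lambda$ satisfies
\[
|p(v)|\le C\gamma\,(2C_1^2)^j(1+|v|/s)^j .
\]
We set
\[
\nu=\rho+\chi\beta+\chi_1p,\qquad f=(1-\chi)\beta-\chi_1p .
\]
Then $\nu+f=\rho+\beta$, and the definition of $p$ says that
\begin{equation}\label{e.mom}
\int_{|u|\ge s}f(u)\,u^{-k}\,du=0,\qquad k=0,1,\dots,j .
\end{equation}

\emph{Estimates.} Let $|\im v|<2h$ and $D=\dist(\re v,[2s,3s])$. Then $1+|v|/s\le5+D\le6e^{D^2/2}$. Put $C_2=12eC_1^2$ and choose
\[
\gamma=(2C_2)^{-j}.
\]
From \eqref{e.cut} we get $|\chi_1p(v)|\le C2^{-j}e^{-jD^2/2}$. Using also \eqref{e.beta}, and \eqref{e.cut} for $\chi$ and for $1-\chi$, we find that in the strip $|\im v|<2h$
\begin{align}
|\nu(v)-\rho(v)|&\le C2^{-j}\exp\big(-\tfrac j2\dist(\re v,[-3s,3s])^2\big),\label{e.nu}\\
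|f(v)|&\le Ce^{-js^2/2}\qquad\text{if }|\re v|\le s.\label{e.f}
\end{align}
Property (a) follows from \eqref{e.beta} and \eqref{e.nu}. Since $\rho$ is strictly positive, \eqref{e.nu} shows that $\nu>0$ on $[-4s,4s]$ for large $j$. Consequently
\begin{equation}\label{e.neg}
\int_\R\max(-\nu,0)\,du\le Ce^{-js^2/2}.
\end{equation}

Let $F$ be as in (d). Deform the line $\R+ih$ to the union of the real rays $|u|\ge s$ and the broken line $\Gamma$ with vertices $-s$, $-s+ih$, $s+ih$, $s$. The deformation takes place inside $Z$. By \eqref{e.f}, the measure $f(v)\,dv$ on $\Gamma$ has total variation at most $Ce^{-js^2/2}$.

On the rays we expand $F(u)=\sum_{k\ge0}F_ku^{-k}$, where $F_k$ is the mean of $\zeta^kF(\zeta)$ over the circle $|\zeta|=r$. By \eqref{e.mom},
\[
\int_{|u|\ge s}fF\,du=\sum_{k>j}F_k\int_{|u|\ge s}f(u)u^{-k}\,du .
\]
The right-hand side is the integral of $F$ against a fixed measure on that circle, of total variation at most $\|f\|_{L^1}\sum_{k>j}(r/s)^k\le C(r/s)^j$. Let $\kappa$ be the sum of this measure and the measure on $\Gamma$. Then (d) holds.

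Finally, fix $s$ so large that $r/s$ and $e^{-s^2/2}$ are at most $(2C_2)^{-M-1}$. This is possible because $C_2$ is absolute. Then $\|\kappa\|$ and \eqref{e.neg} are at most $C\gamma^{M+1}$, and (b) holds for all large even $j$.
\end{proof}

The measure $\kappa$ charges the lower half-plane, so a site whose potential is drawn from $\kappa$ may amplify waves. The third lemma shows that extra absorption at the neighbors of this site compensates for it. From now on
\[
r=8K^3/h+4 .
\]
Let $A\in\cA(K)$, let $X$ be finite, and let $0<\gamma\le h/2$. Put
\[
a_{xy}=|A_{xy}|^{2/3},\qquad t_{xy}=\frac hK\,a_{xy},\qquad \mathcal N(x)=\{y\ne x:\ t_{xy}\ge\gamma\}.
\]
The relation $y\in\mathcal N(x)$ is symmetric, and
\begin{equation}\label{e.t}
\sum_yt_{xy}\le h,\qquad 1+\#\mathcal N(x)\le1/\gamma .
\end{equation}
For $Y\subset X$ let $\tau_y(Y)=\max\{t_{xy}:x\in Y\cap\mathcal N(y)\}$, where the maximum over the empty set is $0$. For $v\in\C^X$ define
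\[
L(v,z)=A+\diag(v)+i\gamma-z .
\]

\begin{lemma}\label{l.diss}
Let $|z|\le\gamma/2$ and $D\subset X$. Suppose that $|v_x|\ge r$ for $x\in D$, and $\im v_y\ge\tau_y(D)$ for $y\notin D$. Put $T=8K^3/\gamma+3$. Then there is a matrix $U=\diag(U_x)$ with $|U_x|\le1$ such that $Q=UL(v,z)$ satisfies
\[
\im Q\ge\gamma/4,\qquad |Q_{xy}|\le|A_{xy}|+T\delta_{xy}.
\]
For given $z$, the number $U_x$ depends only on $v_x$ and on whether $x\in D$. In particular, $\|L(v,z)^{-1}\|=\|Q^{-1}U\|\le4/\gamma$.
\end{lemma}

\begin{proof}
Let $w_x=v_x+i\gamma-z$ and $D'=\{x\notin D:|w_x|>T\}$. Note that $|w_x|\ge r-1$ on $D$, and $r-1\le T$. Define
\[
U_x=\frac{i(r-1)}{w_x}\ \text{ on }D,\qquad U_x=\frac{iT}{w_x}\ \text{ on }D',\qquad U_x=1\ \text{ elsewhere}.
\]
The bounds on $U_x$ and $Q_{xy}$ are clear. Since $A$ is Hermitian and $|U_x-1|\le2$,
\[
\im\langle\psi,Q\psi\rangle\ge\sum_y\im(U_yw_y)|\psi_y|^2-\sum_{x\in D\cup D'}\sum_y2|A_{xy}||\psi_x||\psi_y| .
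\]
We estimate the last sum by
\[
2|A_{xy}||\psi_x||\psi_y|\le\lambda a_{xy}|\psi_x|^2+\lambda^{-1}a_{xy}^2|\psi_y|^2,
\]
with $\lambda=8K^2/h$ for $x\in D$ and $\lambda=8K^2/\gamma$ for $x\in D'$. The first terms cost at most $8K^3/h$ at each site of $D$, and at most $8K^3/\gamma$ at each site of $D'$. The second terms cost, at a site $y$, at most
\[
c_y=\frac h{8K^2}\sum_{x\in D}a_{xy}^2+\frac\gamma{8K^2}\sum_{x\in D'}a_{xy}^2\le\frac18\max_{x\in D}t_{xy}+\frac\gamma8 .
\]
We always have $c_y\le1$. So for $y\in D\cup D'$ the remaining coefficient of $|\psi_y|^2$ is at least $2$, by the choice of $r$ and $T$. For any other $y$ we have $\max_{x\in D}t_{xy}\le\tau_y(D)+\gamma$ and $\im w_y\ge\tau_y(D)+\gamma/2$. Hence the remaining coefficient is at least $\gamma/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
It suffices to continue $\overline G$ to a disc centered at a given real point, with a radius and a bound that do not depend on $A$. Indeed, finitely many such discs cover $J$, and the continuations agree on their intersections. Translating $\rho$, we may assume that the center is $0$.

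Apply Lemma \ref{l.cauchy} with $r$ as above and $M=8$. In what follows $C$ depends only on $\rho$ and $K$, and $\gamma$ is small in terms of $\rho$ and $K$. Let $m=\int_\R\nu$. Taking $F=1$ in (c) and (d) gives
\begin{equation}\label{e.mass}
m+\kappa(Z)=1 .
\end{equation}
For $0\le t\le h$ let $\nu_t$ be the measure $\nu(v)\,dv$ on the line $\R+it$. Its mass is $m$. By (b) and \eqref{e.mass}, $|m-1|\le\gamma^8$ and $\|\nu_0\|\le1+3\gamma^8$. By (a) and Cauchy's formula, $\nu'$ is uniformly bounded in $L^1$ on these lines, so $\|\nu_t\|\le\|\nu_0\|+Ct$. In particular
\begin{equation}\label{e.copy}
\|\nu_t/m\|\le1+Ct,\qquad\gamma\le t\le h .
\end{equation}

\emph{Step 1: deformation of the contours.} Let $X$ be finite, $|z|<\gamma/2$ and $\im z>0$. Write $G(v)=L(v,z)^{-1}$. The entries of $G$ are rational in each $v_x$, and $\|G(v)\|\le1/\im z$ when all $\im v_x\ge-\gamma$. Moreover, $(H-z)^{-1}$ is the value of $G$ at $v_x=V_x-i\gamma$. Applying (c) in each variable and expanding the product, we get
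\[
\overline G(z)=\sum_{Y\subset X}\int_{\R^X}G(v)\prod_{x\in Y}f(v_x)\prod_{y\notin Y}\nu(v_y)\,dv .
\]
In the term indexed by $Y$, move $v_x$ to the line $\R+ih$ for $x\in Y$, and move $v_y$ to the line $\R+i\tau_y(Y)$ for $y\notin Y$. This is allowed by (a). We are now inside the set
\begin{equation}\label{e.region}
\{v:\ v_x\in Z\text{ for }x\in Y,\quad\im v_y=\tau_y(Y)\text{ for }y\notin Y\}.
\end{equation}
At every point of this set Lemma \ref{l.diss} applies with
\begin{equation}\label{e.D}
D=\{x\in Y:|v_x|\ge r\},
\end{equation}
because $\tau_y(D)\le\tau_y(Y)\le h$ for all $y$. So $\|G\|\le4/\gamma$ on \eqref{e.region}, and we may apply (d) to the variables $v_x$, $x\in Y$, one after another. The result is
\begin{equation}\label{e.repr}
\overline G(z)=\sum_{Y\subset X}\int L(v,z)^{-1}\prod_{x\in Y}d\kappa(v_x)\prod_{y\notin Y}d\nu_{\tau_y(Y)}(v_y).
\end{equation}
The measures here do not depend on $z$, and Lemma \ref{l.diss} holds for all $|z|\le\gamma/2$. Thus \eqref{e.repr} continues $\overline G$ to the disc $|z|<\gamma/2$. It remains to bound this continuation uniformly in $X$.

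\emph{Step 2: passage to a product measure.} In \eqref{e.repr} the measure at $y$ depends on whether the neighbors of $y$ lie in $Y$. We remove this dependence by letting each site of $Y$ carry replacement values for its neighbors. Consider the disjoint union
\[
\Xi_x=\R\ \sqcup\ \Big(Z\times\prod_{y\in\mathcal N(x)}(\R+it_{xy})\Big).
\]
Let $\m_x$ be equal to $\nu_0$ on the first component, and to $\kappa\otimes\bigotimes_{y\in\mathcal N(x)}(\nu_{t_{xy}}/m)$ on the second one. By \eqref{e.mass} its mass is $1$. By \eqref{e.t} and \eqref{e.copy},
\[
\|\m_x\|\le1+3\gamma^8+\gamma^8e^{Ch}\le1+C\gamma^8 .
\]

Given $\xi\in\prod_x\Xi_x$, let $Y$ be the set of those $x$ for which $\xi_x$ lies in the second component. Define $v=v(\xi)$ as follows.
\begin{itemize}
\item If $x\in Y$, then $v_x$ is the $Z$-coordinate of $\xi_x$.
\item If $y\notin Y$ and $Y\cap\mathcal N(y)=\emptyset$, then $v_y=\xi_y$.
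\item If $y\notin Y$ and $Y\cap\mathcal N(y)\ne\emptyset$, take the site $x\in Y\cap\mathcal N(y)$ with the largest $t_{xy}$, breaking ties by a fixed order on $X$. Then $v_y$ is the $y$-coordinate of $\xi_x$.
\end{itemize}
Fix $Y$ and integrate out the coordinates that are not used. Each unused replacement value contributes a factor $1$. In the third case the unused $\xi_y$ contributes a factor $m$, which cancels the normalization of the value that replaces it. Therefore \eqref{e.repr} takes the form
\[
\overline G(z)=\int L(v(\xi),z)^{-1}\,d\m(\xi),\qquad \m=\bigotimes_x\m_x .
\]

\emph{Step 3: the uniform bound.} Fix $|z|<\gamma/2$. Write $L^{-1}=Q^{-1}U$ as in Lemma \ref{l.diss}, with $D$ given by \eqref{e.D}. The $y$-th rows of $Q$ and $U$ depend only on the coordinates of $\xi$ in $\{y\}\cup\mathcal N(y)$. So Lemma \ref{l.product} applies with
\[
\varepsilon=C\gamma^8,\qquad n\le1/\gamma,\qquad B=K^{3/2}+T\le C/\gamma,\qquad\delta=\gamma/4 .
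\]
Here $\theta\le C\gamma^3$ and $\theta B\le C\gamma^2$. For small $\gamma$ we conclude that
\begin{equation}\label{e.final}
\|\overline G(z)\|\le16/\gamma,\qquad|z|<\gamma/2 .
\end{equation}

If $X$ is infinite, exhaust it by finite sets. The restrictions of $A$ belong to $\cA(K)$, and for $\im z>0$ the corresponding resolvents, extended by zero, converge strongly to $(H-z)^{-1}$. By Vitali's theorem all matrix elements of the averaged resolvents converge in the whole disc. The limit is weakly holomorphic and satisfies \eqref{e.final}, so it is norm-holomorphic. This proves Theorem \ref{t.main}.
\end{proof}

\section{The density of states and the role of the row condition}\label{s.3}

For a unit vector $\psi\in\ell^2(X)$ consider the averaged spectral measure
\[
\mu_\psi(I)=\E\,\langle\psi,\one_I(H)\psi\rangle .
\]
For an ergodic operator on $\Z^d$ or on a Cayley graph, the density of states measure is $\mu_{\delta_o}$, where $o$ is the origin. For finite $X$ the mean eigenvalue distribution is the average of $\mu_{\delta_x}$ over $x\in X$.

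\begin{coro}\label{c.dos}
Let $\rho$ be admissible and $K\ge 1$.
\begin{enumerate}
\item For $A\in\cA(K)$ every measure $\mu_\psi$ has a real analytic density on $\R$. Near a compact interval $J$, this density is holomorphic and bounded on a complex neighborhood of $J$. The neighborhood and the bound depend only on $\rho$, $K$ and $J$.
\item Let $A_n\in\cA(K)$ be finite matrices such that the mean eigenvalue distributions of $A_n+V$ converge weakly. Then the limit has a real analytic density, and the densities converge to it locally uniformly together with all derivatives.
\end{enumerate}
\end{coro}

\begin{proof}
The function $g(z)=\langle\psi,\overline G(z)\psi\rangle$ continues the Stieltjes transform of $\mu_\psi$. By Stieltjes inversion, the density is the restriction to $\R$ of $(g(z)-\overline{g(\bar z)})/2\pi i$. This gives (1), and (2) follows from (1) by Montel's theorem.
\end{proof}

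Part (2) applies to any sequence of graphs of bounded degree that converges in the sense of Benjamini and Schramm, such as boxes in $\Z^d$ or regular graphs of growing girth. It gives convergence of the mean eigenvalue density with no smoothing in the energy. By Remark \ref{r.random}, part (1) applies when $A$ is itself an ergodic Schr\"odinger operator with a bounded potential. The IDS of such an operator may be no better than log-H\"older. It becomes real analytic after adding independent Gaussian noise of any positive variance.

For Gaussian potentials the continuation is uniform in the energy, and this has a dynamical meaning: the coherent part of any wave dies out exponentially fast.

\begin{theorem}\label{t.gauss}
Let $\rho$ be a centered Gaussian density of any positive variance, and let $K\ge1$. There are $c,C>0$ such that for all $A\in\cA(K)$
\[
\big\|\E\,e^{-it(A+V)}\big\|\le Ce^{-c|t|},\qquad t\in\R .
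\]
\end{theorem}

\begin{proof}
At large energies we use the random walk expansion, as in \cite{CFS}. For $\im z>0$ put $m_k(z)=\int\rho(v)(v-z)^{-k}dv$. Rotate both real half-axes into the lower half-plane by the angle $\pi/8$. The Gaussian still decays on the new contour. For large $E_0$ this continues $m_k$ to the domain $\Omega=\{\im z>-1,\ |z|>E_0\}$, where
\[
|m_k(z)|\le(C/|z|)^k,\qquad m_1(z)=-1/z+O(|z|^{-2}).
\]
For large $\im z$ the Neumann series in $A$ gives
\[
\overline G(z)_{xy}=\sum_{l\ge0}(-1)^l\sum_{x=x_0,x_1,\dots,x_l=y}A_{x_0x_1}\cdots A_{x_{l-1}x_l}\prod_{w\in X}m_{k_w}(z),
\]
where $k_w$ is the number of visits of the path to $w$. By the Schur test the $l$-th term has norm at most $K^{3l/2}(C/|z|)^{l+1}$. So the series converges in $\Omega$ if $E_0$ is large.

Combine this with Theorem \ref{t.main} for $J=[-E_0,E_0]$. We find $c\in(0,1)$ such that $R(z)=\overline G(z)+(z+i)^{-1}$ is holomorphic near the strip $-c\le\im z\le1$, and $\|R(z)\|\le C(1+|z|)^{-2}$ in this strip. For $\im z>0$,
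\[
R(z)=i\int_0^\infty e^{itz}\big(\E\,e^{-itH}-e^{-t}\big)\,dt .
\]
Fourier inversion and a shift of the contour give, for $t>0$,
\[
\E\,e^{-itH}-e^{-t}=\frac1{2\pi i}\int_{\R-ic}e^{-itz}R(z)\,dz .
\]
The right-hand side has norm at most $Ce^{-ct}$. For $t<0$ take adjoints.
\end{proof}

Wegner's estimate holds for every Hermitian matrix $A$, and for the Cauchy density so does the conclusion of Theorem \ref{t.main}. One may therefore ask whether \eqref{e.rows} could be replaced by $\|A\|\le K$. It cannot, even for the Gaussian density and the mean eigenvalue distribution. The obstruction is a cubic root cusp, of the kind found by Biane \cite{Bi1} for free convolutions with the semicircle law.

\begin{prop}\label{p.cusp}
Let $\rho$ be the standard Gaussian density and $\alpha>1/3$. For a finite Hermitian matrix $A$ let $n_A$ be the mean eigenvalue density of $A+V$. There is no constant $C$ such that $|n_A(E)-n_A(0)|\le C|E|^\alpha$ for all $|E|\le1$ and all $A$ with $\|A\|\le1$.
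\end{prop}

\begin{proof}
Write $g_\mu(z)=\int(u-z)^{-1}d\mu(u)$, and let $\mu_1=\rho\,du$ and $\mu_2=\frac12(\delta_{-1}+\delta_1)$. Let $A_N$ be the $2N\times2N$ matrix with $N$ eigenvalues $1$ and $N$ eigenvalues $-1$ in a Haar distributed orthonormal basis of $\C^{2N}$. We use two known facts. First, the mean eigenvalue distribution of $A_N+V$, averaged also over the basis, converges weakly to the free convolution $\mu=\mu_1\boxplus\mu_2$, see \cite{Vo,PV}. Second, there is a unique pair of holomorphic self-maps $\omega_1,\omega_2$ of the upper half-plane, with $\omega_k(i\eta)/i\eta\to1$ as $\eta\to\infty$, such that
\[
g_\mu(z)=g_{\mu_1}(\omega_1(z))=g_{\mu_2}(\omega_2(z))=-\frac1{\omega_1(z)+\omega_2(z)-z},
\]
see \cite{Bi2,BB}.

Suppose that the constant $C$ exists. We may take $\alpha<1$. The Poisson integral of $n_A$ at the point $i\eta$ then equals $n_A(0)+O(\eta^\alpha)$, uniformly in $A$. Averaging over the basis and letting $N\to\infty$ along a subsequence, we get
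\begin{equation}\label{e.holder}
\im g_\mu(i\eta)=\mathrm{const}+O(\eta^\alpha),\qquad\eta\to0 .
\end{equation}

Both $\mu_1$ and $\mu_2$ are symmetric. By uniqueness, $\omega_1(i\eta)=ia$ and $\omega_2(i\eta)=ib$ with $a,b>0$. Set
\[
\varphi(a)=\Big(\int\frac{a\,\rho(u)\,du}{a^2+u^2}\Big)^{-1}-a .
\]
The equations above become
\[
\frac1{\im g_\mu(i\eta)}=a+\varphi(a)=b+\frac1b=a+b-\eta .
\]
Hence $a>\eta$ and
\begin{equation}\label{e.sub}
\eta=\frac1{a-\eta}-\varphi(a).
\end{equation}
The function $\varphi$ is bounded near $0$, and $\varphi(a)<1/a$ by Jensen's inequality. So \eqref{e.sub} forces $a\to\infty$ as $\eta\to0$. The second and fourth moments of $\rho$ are $1$ and $3$, which gives $\varphi(a)=a^{-1}-2a^{-3}+O(a^{-5})$. Now \eqref{e.sub} yields $\eta\sim2a^{-3}$. Therefore $\im g_\mu(i\eta)\sim(\eta/2)^{1/3}$, in contradiction with \eqref{e.holder}.
\end{proof}

The rows of a matrix of norm $1$ are bounded in $\ell^2$. Thus Theorem \ref{t.main} holds for matrices of bounded norm whose rows are uniformly $p$-summable with $p\le2/3$, and it fails for $p=2$. We do not know the critical value of $p$.

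\begin{thebibliography}{BCKP}

\bibitem[AK]{AK} V. Acosta, A. Klein, Analyticity of the density of states in the Anderson model on the Bethe lattice, \emph{J. Statist. Phys.} 69 (1992), 277--305.

\bibitem[AM]{AM} M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} 157 (1993), 245--278.

\bibitem[BB]{BB} S. Belinschi, H. Bercovici, A new approach to subordination results in free probability, \emph{J. Anal. Math.} 101 (2007), 357--365.

\bibitem[Bi1]{Bi1} P. Biane, On the free convolution with a semi-circular distribution, \emph{Indiana Univ. Math. J.} 46 (1997), 705--718.

\bibitem[Bi2]{Bi2} P. Biane, Processes with free increments, \emph{Math. Z.} 227 (1998), 143--174.

\bibitem[Bo]{Bo} C. Bordenave, Logarithmic regularity of spectral measures on infinite graphs, arXiv:2606.03006.

\bibitem[BCKP]{BCKP} A. Bovier, M. Campanino, A. Klein, J. F. Perez, Smoothness of the density of states in the Anderson model at high disorder, \emph{Comm. Math. Phys.} 114 (1988), 439--461.

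\bibitem[CK]{CK} M. Campanino, A. Klein, A supersymmetric transfer matrix and differentiability of the density of states in the one-dimensional Anderson model, \emph{Comm. Math. Phys.} 104 (1986), 227--241.

\bibitem[CT]{CT} J.-M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Comm. Math. Phys.} 34 (1973), 251--270.

\bibitem[CFS]{CFS} F. Constantinescu, J. Fr\"ohlich, T. Spencer, Analyticity of the density of states and replica method for random Schr\"odinger operators on a lattice, \emph{J. Statist. Phys.} 34 (1984), 571--596.

\bibitem[CS1]{CS1} W. Craig, B. Simon, Subharmonicity of the Lyaponov index, \emph{Duke Math. J.} 50 (1983), 551--560.

\bibitem[CS2]{CS2} W. Craig, B. Simon, Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices, \emph{Comm. Math. Phys.} 90 (1983), 207--218.

\bibitem[DFS]{DFS} M. Disertori, L. Fresta, L. Schonlau, Density of states for random Schr\"odinger operators with linearly correlated heavy-tailed disorder, arXiv:2611.30529.

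\bibitem[DK]{DK} D. R. Dolai, M. Krishna, Smoothness of integrated density of states of the Anderson model on Bethe lattice in high disorder, arXiv:2204.08660.

\bibitem[DKM]{DKM} D. R. Dolai, M. Krishna, A. Mallick, Regularity of the density of states of random Schr\"odinger operators, \emph{Comm. Math. Phys.} 378 (2020), 299--328.

\bibitem[ET]{ET} J. T. Edwards, D. J. Thouless, Regularity of the density of states in Anderson's localized electron model, \emph{J. Phys. C} 4 (1971), 453--457.

\bibitem[FH]{FH} J. Fischer, D. Hasler, On Lipschitz equicontinuity of random Schr\"odinger operators on lattices, arXiv:2611.32521.

\bibitem[F]{F} L. Fresta, Supersymmetric cluster expansions and applications to random Schr\"odinger operators, arXiv:2004.00145.

\bibitem[GaK]{GaK} Z. Gan, H. Kr\"uger, Optimality of log H\"older continuity of the integrated density of states, arXiv:0906.3300.

\bibitem[GK]{GK} A. Gorodetski, V. Kleptsyn, Log H\"older continuity of the rotation number, arXiv:2410.15462.

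\bibitem[Ka]{Ka} M. Kaminaga, Strong-disorder expansion of the root-averaged density of states for the Anderson model on the Bethe lattice, arXiv:2605.00478.

\bibitem[KKN]{KKN} M. Kaminaga, M. Krishna, S. Nakamura, A note on the analyticity of density of states, arXiv:1205.0077.

\bibitem[KK]{KK} W. Kirsch, M. Krishna, Analyticity of density of states for the Cauchy distribution, arXiv:2006.15840.

\bibitem[Kl]{Kl} A. Klein, Extended states in the Anderson model on the Bethe lattice, \emph{Adv. Math.} 133 (1998), 163--184.

\bibitem[Ll]{Ll} P. Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states, \emph{J. Phys. C} 2 (1969), 1717--1725.

\bibitem[Mo]{Mo} A. Mookerjee, A new formalism for the study of configuration-averaged properties of disordered systems, \emph{J. Phys. C} 6 (1973), L205--L208.

\bibitem[PV]{PV} L. Pastur, V. Vasilchuk, On the law of addition of random matrices, \emph{Comm. Math. Phys.} 214 (2000), 249--286.

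\bibitem[ST]{ST} B. Simon, M. Taylor, Harmonic analysis on $SL(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model, \emph{Comm. Math. Phys.} 101 (1985), 1--19.

\bibitem[Vo]{Vo} D. Voiculescu, Limit laws for random matrices and free products, \emph{Invent. Math.} 104 (1991), 201--220.

\bibitem[W]{W} F. Wegner, Bounds on the density of states in disordered systems, \emph{Z. Phys. B} 44 (1981), 9--15.

\end{thebibliography}

\end{document}
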